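# Harmonic functions vanishing on circular cones, via Euler's integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the harmonic functions vanishing on any right circular cone in $\mathbb R^3$, other than a plane, form a finite-dimensional space. Equivalently, great circles are the only circles on $S^2$ on which eigenfunctions of arbitrarily large eigenvalue can vanish. For the cone $x_1^2+x_2^2=2x_3^2$ the dimension is exactly three, as Agranovsky conjectured. The main tool is Euler's three-term recurrence for integrals of powers of a quadratic, used at every prime.

## 1. Introduction

Let $P_n^m(x)=(1-x^2)^{m/2}P_n^{(m)}(x)$, $0\le m\le n$, be the associated Legendre functions. A function harmonic near $0\in\mathbb R^3$ has an expansion
$$\sum c_{nm}\,r^nP_n^{|m|}(\cos\theta)e^{im\varphi}.$$
It vanishes on the cone $\theta=\theta_0$ exactly when $c_{nm}P_n^{|m|}(\cos\theta_0)=0$ for all $n,m$. The same condition decides whether an eigenfunction on $S^2$ vanishes on the circle $\theta=\theta_0$. So the following two problems concern the pairs $(n,m)$ for which $P_n^m$ vanishes at a given point.

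1. **The latitude problem.** Bourgain and Rudnick [BR] proved that on the standard flat two-torus only segments of closed geodesics lie in nodal sets of arbitrarily large eigenvalue. Can a circle of latitude other than the equator do so on $S^2$? This is stated as open in [MW] and [TZ].
2. **Agranovsky's conjecture** ([Ag], as formulated in [Gr]). This is the statement of Theorem A below. Even finite-dimensionality for that cone was open [MW, Conjecture 1].

### Previous results

- Mangoubi and Weller Weiser [MW] proved that $P_n^m(1/\sqrt3)=0$ forces $m$ to be even and $n\equiv2$ or $5\pmod 8$, with at most one $n$ for each $m$.
- Greilhuber [Gr] proved that the space is two-dimensional for a *generic* quadratic harmonic cone. This does not cover circular cones.
- For $m=0$, Kadets and Mangoubi [KM] proved finiteness at every nonzero point, and Deng [De] proved Stieltjes' irreducibility conjecture.
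- Nguyen-Dang [ND] extended irreducibility to $P_n^{(m)}$, with any root at $0$ removed, for large $n$ and $m$ up to about $n/17$. He also proved that $P_n^m(1/\sqrt3)=0$ with $n$ large implies $23m>4(n-1)$.

### New results

**Theorem A.** *We have $P_n^m(1/\sqrt3)=0$ if and only if $(n,m)=(2,0)$ or $(5,2)$. Hence the functions harmonic near $0$ that vanish on $x_1^2+x_2^2=2x_3^2$ are exactly*
$$(x_1^2+x_2^2-2x_3^2)\bigl(c_0+c_1x_1x_2x_3+c_2(x_1^2-x_2^2)x_3\bigr).$$

**Theorem B.** *For every $x$ with $0<|x|<1$, only finitely many pairs $(n,m)$ satisfy $P_n^m(x)=0$. Consequently:*

1. *A circle on $S^2$ that is not a great circle lies in the nodal sets of only finitely many linearly independent eigenfunctions.*
2. *In $\mathbb R^3$, and in every odd dimension $D\ge3$, the functions harmonic near $0$ that vanish on a cone $\theta=\theta_0$, $0<\theta_0<\pi/2$, form a finite-dimensional space of polynomials.*

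Theorem B follows from a bound that is uniform in all parameters.

**Theorem C.** *There is an effective absolute constant $c>0$ such that every nonzero root $x$ of every $P_n^{(m)}$ satisfies*
$$[\mathbb Q(x):\mathbb Q]\ge c\,\frac{n-m}{\log n}.$$

**Corollary D.** *For all large $n$ and all $0\le m\le n-n^{0.53}$, the polynomial $P_n^{(m)}(x)$, divided by $x$ if $n-m$ is odd, is irreducible over $\mathbb Q$.*

### Method and credits

Euler [Eu, §§9–11] differentiates $x^j\sqrt{a^2-2bx+cx^2}$ and integrates up to a root of the quadratic. The boundary term vanishes and leaves a three-term recurrence. Each of his integrals has the form
$$(\text{algebraic coefficient})\cdot(\text{logarithm})+(\text{algebraic part}).$$
We apply this to the $n$-th power of a quadratic. The coefficient of the logarithm is then essentially $P_n^m(x)$. When it vanishes, the integral is algebraic, and the determinant formula for the recurrence (compare [Eu, §26]) controls the derivative of $P_n^m$ at every prime. We then apply the product formula.

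Comparing real and $p$-adic sizes through a second solution is also the strategy of [De, ND]. The main new ingredient is Lemma 4, which is sharp enough for every ratio $m/n$. We also use the Holt–Ille variable as in [MW], Sonin's monotonicity argument, Lucas-type congruences, and the generic-point argument of Dwork and Robba [DR]. None of the previous results listed above is assumed.

## 2. Notation and the real estimate

Put
$$k=n-m=2\kappa+\varepsilon,\qquad a=n+m=2A+\varepsilon,\qquad \varepsilon\in\{0,1\}.$$
Then $n=\kappa+A+\varepsilon$ and $m=A-\kappa$. We assume $\kappa\ge1$, since otherwise $P_n^{(m)}$ has no nonzero root. With $y^{\underline i}=y(y-1)\cdots(y-i+1)$, define
$$F(s)={}_2F_1(-\kappa,-A;\varepsilon+\tfrac12;s)=\sum_{i=0}^{\kappa}f_is^i,\qquad f_i=\frac{4^i\kappa^{\underline i}A^{\underline i}}{(2i+\varepsilon)!}.$$
Comparing coefficients shows that $g(b)=b^\varepsilon F(b^2/4)$ satisfies
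$$(b^2-4)g''-(2n-1)bg'+(n^2-m^2)g=0. \tag{1}$$
Substituting $b=2\sqrt{-1}\,\sinh\xi$, we find that
$$Y(\xi)=\frac{\sinh^\varepsilon\xi}{\cosh^n\xi}\,F(-\sinh^2\xi)\quad\text{satisfies}\quad Y''+Q(\xi)Y=0,\quad Q(\xi)=\frac{n(n+1)}{\cosh^2\xi}-m^2. \tag{2}$$
This calculation holds for any integer $A$, provided $n=\kappa+A+\varepsilon$ and $m=A-\kappa$.

Equation (2) is the associated Legendre equation in the variable $x=\tanh\xi$. By parity, $Y$ is a multiple of $P_n^m(\tanh\xi)$. The roots of $F$ are therefore the numbers
$$z=-\frac{x^2}{1-x^2},$$
where $x$ is a nonzero root of $P_n^{(m)}$. They are simple and negative. Fix such a root $z$ and put
$$X=zF'(z)\in\mathbb Q(z)^\times,\qquad Q=\frac{n(n+1)}{1-z}-m^2,\qquad Q_0=n(n+1)-m^2.$$

**Lemma 1.** *We have $Q>0$ and*
$$X^2\ge\tfrac14|z|^{1-\varepsilon}(1-z)^{n-1}\,Q/Q_0^{\varepsilon}.$$

*Proof.* Write $z=-\sinh^2\xi_0$ with $\xi_0>0$. The function $Q(\xi)$ decreases for $\xi>0$. If $Q(\xi_0)\le0$, then $|Y|$ is convex and increasing beyond its zero $\xi_0$. This is impossible because $Y$ is bounded.

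On $[0,\xi_0]$ the function $Y^2+Y'^2/Q(\xi)$ has derivative $-Q'(\xi)Y'^2/Q(\xi)^2\ge0$. Its value at $0$ is $Q_0^{-\varepsilon}$. Its value at $\xi_0$ is $4|z|^{\varepsilon-1}(1-z)^{1-n}X^2/Q$. ∎

## 3. Euler's integrals

Let $f(t)=t+b+t^{-1}$, and define $T_j=T_{n,j}\in\mathbb Z[b]$ by $f^n=\sum_jT_jt^j$. The multinomial theorem gives
$$T_m=M\,b^\varepsilon F(b^2/4),\qquad M=\frac{n!}{\kappa!\,A!}\in\mathbb Z.$$
A dot will denote $\partial/\partial b$. Now specialize $b$ so that $b^2=4z$. Then
$$T_m=0,\qquad \dot T_m=2Mb^{\varepsilon-1}X. \tag{3}$$

Let $t_\pm$ be the roots of $t^2+bt+1$ and put $\delta=t_+-t_-$, so that $\delta^2=4(z-1)$. Along a fixed path avoiding $0$, define
$$I_j=\int_{t_-}^{t_+}f^n\,t^{-j-1}\,dt.$$
The coefficient of the logarithm in $I_j$ is $T_j$. Hence $U=I_m$ is algebraic:
$$U=\sum_{j\ne m}T_j\,\frac{t_+^{\,j-m}-t_-^{\,j-m}}{j-m}. \tag{4}$$

**Lemma 2.** *The number $S=\dfrac{a!\,k!}{n!\,\kappa!\,A!}$ is an integer, and*
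$$SUX=\pm\, b^{1-\varepsilon}\delta^{2n-1}. \tag{5}$$

*Proof.* Integrate $d(f^{n+1}t^{-j})$ from $t_-$ to $t_+$, and also around $0$. This shows that both $u_j=I_j$ and $u_j=T_j$ satisfy Euler's recurrence
$$(n+1+j)u_{j+1}+jb\,u_j-(n+1-j)u_{j-1}=0.$$
So $W_j=T_{j+1}I_j-T_jI_{j+1}$ satisfies $(n+1+j)W_j=-(n+1-j)W_{j-1}$. The initial value is
$$W_{-n-1}=\int_{t_-}^{t_+}(t^2+bt+1)^n\,dt=\pm\frac{n!^2\,\delta^{2n+1}}{(2n+1)!}.$$
Therefore
$$T_{m+1}U=W_m=\pm\frac{n!^2\,\delta^{2n+1}}{k!\,(a+1)!}.$$

Next, the identity $(n\pm t\partial_t)f^n=(b+2t^{\pm1})\partial_bf^n$ gives $(n\pm j)T_j=b\dot T_j+2\dot T_{j\mp1}$. Take the lower sign with $j=m$ and the upper sign with $j=m+1$. This yields $(a+1)T_{m+1}=-\delta^2\dot T_m/2$. Together with (3), this proves (5).

For a prime power $q$, let $\alpha=\{k/2q\}$ and $\beta=\{a/2q\}$ be fractional parts. By Legendre's formula, $q$ contributes
$$s_q=\lfloor2\alpha\rfloor+\lfloor2\beta\rfloor-\lfloor\alpha+\beta\rfloor\ge0 \tag{6}$$
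to the valuation of $S$. So $S$ is an integer. ∎

## 4. The $p$-adic estimates

Fix any embedding of $\mathbb Q(t_+)$ in $\overline{\mathbb Q}_p$. In this section $v(p)=1$ and $|\cdot|=p^{-v(\cdot)}$. If $|b|\le1$, then $t_\pm$ are units.

**Lemma 3.** *We always have*
$$|X|\ge\frac1{4n}\max(1,|4z|)^{\kappa}\min(1,|4z|).$$
*If $z=-1/2$ and $p=3$, then $|X|\ge3/(2n+1)$.*

*Proof.* In each case we bound $U$ and apply (5), using $|S|\le1$.

Suppose $|b|>1$. Then $|\delta|=|b|$, $|T_j|\le|b|^{n-|j|}$ and $|t_\pm^{\,j-m}|\le|b|^{|j|+m}$, where $|j|$ is the ordinary absolute value. By (4), $|U|\le2n|b|^a$. Thus $|X|\ge|b|^{2\kappa}/(2n)$.

Suppose $|b|\le1=|\delta|$. Then $|U|\le2n$, so $|X|\ge|b|/(2n)$.

The remaining case is $|\delta|<1$, which implies $|b|\le1$. Here $U=\Phi(t_+)-\Phi(t_-)$ for a Laurent polynomial $\Phi$ with $\Phi'(t)=(t-t_+)^n(t-t_-)^nt^{-a-1}$. The Taylor series of $\Phi$ at $t_-$ converges at $t_+$ and gives
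$$U=\delta^{2n+1}\sum_{l\ge0}\binom{-a-1}{l}t_-^{-a-1-l}\,\delta^l\int_0^1s^{n+l}(s-1)^n\,ds.$$
The last integral is an integer combination of reciprocals of positive integers at most $2n+l+1$. Hence
$$|U|\le|\delta|^{2n+1}\max_{l\ge0}\,(2n+l+1)|\delta|^l.$$
Since $\delta$ has degree at most $2\kappa\le n$, we have $|\delta|\le2^{-1/n}$. So the maximum is at most $3n+1$, which proves the first assertion.

If $z=-1/2$ and $p=3$, then $|b|=1$ and $|\delta|^2=1/3$. The maximum is then $2n+1$, which proves the second. ∎

**Lemma 4.** *Suppose that $p$ is odd and $|z|=|1-z|=1$.*

**(a)** *$v(X)$ is at most the number of powers $q=p^i\le A$, $i\ge1$, for which $\lfloor k/q\rfloor$ and $\lfloor a/q\rfloor$ are both even.*

**(b)** *$v(X)\le\lfloor\log_p\kappa\rfloor$.*

**(c)** *If $\lfloor k/p\rfloor=1$ and $\lfloor a/p\rfloor$ is odd, then $v(X)\le-1$.*

**(d)** *If $\lfloor k/p\rfloor=2\kappa_1$ and $\lfloor a/p\rfloor=2A_1$ are even, and $T_{A_1+\kappa_1,\,A_1-\kappa_1}(b)$ is a unit, then $v(X)\le0$.*

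*Proof.* The numbers $b,\delta,t_\pm$ are units.

**(a)** Call a power $q$ of $p$ *deficient* if $\{n/q\}<\|m/q\|$, where $\|\cdot\|$ is the distance to $\mathbb Z$.

The coefficients of $T_j$ are the numbers $n!/(u!\,u'!\,u''!)$ with $u+u'+u''=n$ and $u-u'=j$. In Legendre's formula, $q$ contributes zero to the valuation of this number only if $\{u/q\}+\{u'/q\}+\{u''/q\}=\{n/q\}$. That equality implies $\|j/q\|\le\{n/q\}$. Hence every deficient $q$ dividing $j-m$ contributes at least $1$. By (4),
$$v(U)\ge-\#\{q\le a:\ q\text{ is not deficient}\}.$$
By (5) and (6), $v(X)$ is therefore at most the number of non-deficient $q\le a$ with $s_q=0$.

Suppose $s_q=0$ and $\max(\alpha,\beta)\ge1/2$. After possibly interchanging $\alpha$ and $\beta$, we have $\alpha<1/2\le\beta$ and $\alpha+\beta\ge1$. Then
$$\{n/q\}=\alpha+\beta-1<\min(\beta-\alpha,\,1-\beta+\alpha)=\|m/q\|,$$
so $q$ is deficient. Thus every $q$ that is counted has $\alpha,\beta<1/2$. This says that $\lfloor k/q\rfloor$ and $\lfloor a/q\rfloor$ are even. As $q\le a$, it also forces $q\le A$.

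**(b), (c)** Differentiating the hypergeometric equation of $F$ repeatedly gives relations
$$y^{(j)}/j!=\alpha_j(s)\,y+\beta_j(s)\,y',\qquad \alpha_j,\beta_j\in\mathbb Q\Bigl[s,\frac1{s(1-s)}\Bigr],$$
valid for all solutions $y$. Treat $s$ as an indeterminate. Then $\sum_j\beta_j(s)h^j$ is the formal solution at $s$ with value $0$ and derivative $1$. The Wronskian of the equation is $s^{-\varepsilon-1/2}(1-s)^{n-1/2}$. Reduction of order therefore gives
$$\sum_j\beta_j(s)h^j=\phi(h)\int_0^h\frac{w(u)}{\phi(u)^2}\,du,$$
where
$$\phi(h)=\frac{F(s+h)}{F(s)},\qquad w(h)=\Bigl(1+\frac hs\Bigr)^{-\varepsilon-1/2}\Bigl(1-\frac h{1-s}\Bigr)^{n-1/2}.$$

Both series have constant term $1$. Since $p$ is odd, their coefficients are integral for the $p$-adic Gauss valuation on $\mathbb Q(s)$. Only the integration introduces denominators. So, with $e=\lfloor\log_p\kappa\rfloor$,
$$p^e\beta_j\in\mathbb Z_{(p)}\Bigl[s,\frac1{s(1-s)}\Bigr]\qquad(j\le\kappa).$$
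Specialize $s=z$. We have $F(z+h)=F'(z)\sum_{j\le\kappa}\beta_j(z)h^j$, and $z$ and $1-z$ are units. Hence every coefficient $f_i$ of $F$ satisfies
$$v(X)\le e+v(f_i).$$
Taking $i=0$ proves (b).

In case (c) we have $\kappa<p\le k$, so $e=0$. Take $i=(p+1)/2-\varepsilon\le\kappa$. Since $\lfloor a/p\rfloor$ is odd, the least nonnegative residue of $A$ modulo $p$ is at least $i$. So $p\nmid\kappa^{\underline i}A^{\underline i}$, whereas $p\mid(2i+\varepsilon)!$. Thus $v(f_i)\le-1$.

**(d)** Put $n_1=A_1+\kappa_1$, $m_1=A_1-\kappa_1$, $n_0=n-pn_1$ and $m_0=m-pm_1$. The numbers $n_0\pm m_0$ are the residues of $a$ and $k$ modulo $p$. Hence $|m_0|\le n_0$ and $n_0+|m_0|<p$, with ordinary absolute values. So $m_0$ is the only integer in $[-n_0,n_0]$ congruent to $m$ modulo $p$.

From $f^n\equiv f^{n_0}(t^p+b^p+t^{-p})^{n_1}$ we obtain the polynomial congruence
$$T_{n,m}\equiv T_{n_0,m_0}\,T_{n_1,m_1}^{\,p}\pmod p.$$
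The reduction of $b$ is therefore a root of $T_{n_0,m_0}$ modulo $p$. This polynomial is nonzero modulo $p$, has degree less than $p$, and satisfies (1) with parameters $n_0,m_0$. Since $b^2-4$ is a unit, (1) forces the root to be simple. Hence $\dot T_m$ is a unit, and (3) gives $v(X)=-v(M)\le0$. ∎

## 5. Proofs of Theorems C and B and Corollary D

We write $\vartheta$ and $\psi$ for Chebyshev's functions. All implied constants are absolute and effective.

### Proof of Theorem C

Let $d=[\mathbb Q(z):\mathbb Q]\le[\mathbb Q(x):\mathbb Q]$. We show that $k\ll d\log n$, and may assume that $k$ is large.

Let $\langle\cdot\rangle_p$ denote the average over the embeddings of $\mathbb Q(z)$ in $\overline{\mathbb Q}_p$. Let $\langle\cdot\rangle_\infty$ be the average over the complex embeddings, all of which send $z$ to negative roots of $F$. Put
$$\lambda=\langle\log(1-z)\rangle_\infty,\qquad \eta=\sum_{p<\infty}\langle\log^+|4z|\rangle_p,\qquad H=1+\lambda+\eta.$$
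The product formula gives $\langle\log|4z|\rangle_\infty\ge-\eta$. Using the convexity of $u\mapsto\log(1+e^u)$ twice, we get
$$\lambda\ge\log(1+e^{-\eta}/4)\ge\log\tfrac54-\eta/5.$$
With $N=\min(n/k,5)$, it follows that
$$n\lambda+k\eta\ge kN\log\tfrac54\qquad\text{and}\qquad n\lambda+k\eta\gg kH. \tag{7}$$

Let $\mathfrak m$ be the primitive integral minimal polynomial of $z$, with leading coefficient $\ell>0$. Then $\log\ell\le d(\eta+\log4)$ and
$$\max(\ell,|\mathfrak m(0)|)\le|\mathfrak m(1)|=\ell e^{d\lambda}=e^{O(dH)}.$$
Call a prime *bad* if it divides $2\ell\,\mathfrak m(0)\,\mathfrak m(1)$. There are $O(dH)$ bad primes. At every other prime, Lemma 4 applies to all embeddings.

**Real places.** Both $z$ and $(1-z)Q$ are nonzero and have the form $u+u'z$ with $u,u'\in\mathbb Z$. Their norms thus have absolute value at least $1/\ell$. Lemma 1 gives
$$\langle\log|X|\rangle_\infty\ge\tfrac12n\lambda-O(H+\log n).$$

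**Bad primes.** By the product formula, $\sum_p\langle\log\min(1,|4z|)\rangle_p\ge-\eta-\lambda-\log4$. So Lemma 3 gives
$$\sum_{p\text{ bad}}\langle\log|X|\rangle_p\ge\kappa\eta-O(dH\log n).$$

**Other primes.** If $n\ge5k$ or $p^2\le a$, put $\tau_p=\lfloor\log_p\kappa\rfloor$. Otherwise put
$$\tau_p=\begin{cases}1&\text{if }\lfloor k/p\rfloor\text{ is even and positive},\\-1&\text{if }\lfloor k/p\rfloor=1\text{ and }\lfloor a/p\rfloor\text{ is odd},\\0&\text{otherwise.}\end{cases}$$
By Lemma 4(a)–(c), $v(X)\le\tau_p$ at every prime that is not bad. Also $\tau_p\log p\ge-\log n$ for every $p$. The product formula for $X$ now yields
$$n\lambda+k\eta\le2\sum_p\tau_p\log p+O(dH\log n). \tag{8}$$

We claim that for large $k$,
$$2\sum_p\tau_p\log p\le0.99\,kN\log\tfrac54. \tag{9}$$
Together, (7)–(9) give $kH\ll dH\log n$, which proves the theorem.

If $n\ge5k$, the left side of (9) is $2\psi(\kappa)\sim k$. Since $5\log\frac54>1.11$, the claim holds.

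If $n<5k$, put $r=a/k\in[1,9)$, so that $N=(r+1)/2$. The primes $p\le\sqrt a$ contribute $O(\sqrt k)$. By the prime number theorem, uniformly in $r$,
$$\frac1k\sum_p\tau_p\log p=1-\log2-J(r)+o(1).$$
Here $1-\log2=\sum_{j\ge1}\bigl(\frac1{2j}-\frac1{2j+1}\bigr)$, and $J(r)$ is the measure of the set of $t\in(\frac12,1]$ with $\lfloor r/t\rfloor$ odd. Intersecting $(\frac12,1]$ with the intervals $(\frac r2,r]$, $(\frac r4,\frac r3]$ and $(\frac r6,\frac r5]$ gives these bounds:

| Range of $r$ | $J(r)\ge$ | $1-\log2-J(r)\le$ | $\frac N2\log\frac54\ge$ |
|---|---|---|---|
| $[1,1.6]$ | $1/5$ | $0.107$ | $0.111$ |
| $[1.6,3]$ | $1/6$ | $0.141$ | $0.145$ |
| $[3,5]$ | $1/10$ | $0.207$ | $0.223$ |
| $[5,9)$ | $0$ | $0.307$ | $0.334$ |

In each row the third entry is less than $0.98$ times the fourth. This proves (9). ∎

### Proof of Theorem B

Suppose $P_n^m(x)=0$. Then $x$ is algebraic. The inequality $Q>0$ says that $m^2<n(n+1)(1-x^2)$. Hence $m<(n+\frac12)(1-x^2/2)$, and so $k>(nx^2-1)/2$. Theorem C gives
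$$nx^2\ll[\mathbb Q(x):\mathbb Q]\log n,$$
which bounds $n$. The statements for $S^2$ and $\mathbb R^3$ follow as in §1.

In $\mathbb R^D$, separation of variables gives the polar factors $\sin^j\theta\;C_k^{(j+D/2-1)}(\cos\theta)$ with $j,k\ge0$, each with finite multiplicity. For odd $D$, this Gegenbauer polynomial is a multiple of $P_{k+m}^{(m)}$ with $m=j+(D-3)/2$. So only finitely many of these factors vanish at $\theta_0$. ∎

### Proof of Corollary D

Baker, Harman and Pintz [BHP] proved that $[y-y^{0.525},y]$ contains a prime for all large $y$. So there is a prime $p$ with $a<p\le a+2a^{0.525}<2n$. In
$$2^nP_n^{(m)}(x)=\sum_{j=0}^\kappa\frac{(-1)^j(2n-2j)!}{j!\,(n-j)!\,(k-2j)!}\,x^{k-2j},$$
the $j$-th coefficient has $p$-adic valuation $1$ if $2n-2j>p$, and $0$ otherwise. The Newton polygon therefore has an edge of height $1$ and length $2n+1-p$. Hence there is an irreducible rational factor of at least that degree.

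Its cofactor has degree less than $p-a$, and $p-a<ck/\log n$ for large $n$. By Theorem C the cofactor has no nonzero root. ∎

## 6. Proof of Theorem A

Suppose $P_n^m(1/\sqrt3)=0$. Then $z=-1/2$, $b^2=-2$, and $X$ is rational. Lemma 4 applies at every prime $p\ge5$.

### 6.1. The prime 2

The next lemma sharpens the congruences modulo $8$ in [MW].

**Lemma 5.** *The integers $\kappa$ and $A$ are odd, and $v_2(X)=0$. If $\varepsilon=0$, then $n\equiv2\pmod{32}$. If $\varepsilon=1$, then $n\equiv5\pmod{64}$.*

*Proof.* We have $F(-1/2)=G(A)$, where
$$G(y)=\sum_{i=0}^\kappa(-1)^i\binom\kappa i\frac{y^{\underline i}}{\prod_{l=1}^i(2l-1+2\varepsilon)}\in\mathbb Z_{(2)}[y].$$
By Lucas' theorem,
$$G(y)\equiv(1+y)^{\kappa\bmod2}(1+y+y^2)^{\lfloor\kappa/2\rfloor}\pmod 2.$$
Since $G(A)=0$, both $\kappa$ and $A$ are odd. Dividing $G(y)$ by $y-A$ shows that
$$v_2(G(y))=v_2(y-A)\qquad(y\in\mathbb Z). \tag{10}$$
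The number $X$ is obtained from the sum $G(A)$ by multiplying its $i$-th term by $i$. Only the term $i=1$ is then a $2$-adic unit, so $v_2(X)=0$.

Let $\nu=2$ if $\varepsilon=0$, and $\nu=5$ if $\varepsilon=1$. By (10), $v_2(n-\nu)=v_2(G(\nu-\varepsilon-\kappa))$. We evaluate this value of $G$ by using (2) with $A$ replaced by $\nu-\varepsilon-\kappa$. The degree becomes $\nu$ and the order becomes $-\mu$, where $\mu=2\kappa+\varepsilon-\nu$. Write $\mu=2j$. The equation has the solution $e^{\mu\xi}R_\nu(\tanh\xi)$, where
$$R_2(x)=3x^2-3\mu x+\mu^2-1,$$
$$\begin{aligned}R_5(x)={}&-945x^5+945\mu x^4-(420\mu^2-1050)x^3+(105\mu^3-735\mu)x^2\\&-(15\mu^4-195\mu^2+225)x+\mu^5-20\mu^3+64\mu.\end{aligned}$$
Indeed, these polynomials satisfy $((1-x^2)R')'+2\mu R'+\nu(\nu+1)R=0$.

The corresponding $Y$ is the even part of this solution if $\varepsilon=0$, normalized by $Y(0)=1$. It is the odd part if $\varepsilon=1$, normalized by $Y'(0)=1$. At $\tanh\xi=1/\sqrt3$ we have $e^{2\xi}=2+\sqrt3$. Writing $(2+\sqrt3)^j=u+w\sqrt3$ with $u,w\in\mathbb Z$, we obtain
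$$G(2-\kappa)=\frac{3j\,(2ju-3w)}{\mu^2-1}\qquad(\varepsilon=0),$$
$$G(4-\kappa)=\frac{9(j^2-1)\bigl[3\mu(\mu^2+19)w-5(3\mu^2+1)u\bigr]}{(\mu^2-1)(\mu^2-9)(\mu^2-25)}\qquad(\varepsilon=1).$$
Both denominators are odd.

If $\varepsilon=0$, then $j=\kappa-1$ is even. The binomial theorem gives $u\equiv3^{j/2}\pmod4$ and $3w\equiv2j\,3^{j/2}\pmod{16}$. Hence $16\mid2ju-3w$, and the numerator is divisible by $32$.

If $\varepsilon=1$, then $j=\kappa-2$ is odd. For $j=-1$ the numerator vanishes. For $j\ge1$ we have $u\equiv2j\,3^{(j-1)/2}\pmod8$ and $w\equiv3^{(j-1)/2}\pmod4$. So the bracket is congruent to $2jw-u\equiv0\pmod8$. As $8\mid j^2-1$, the numerator is divisible by $64$. ∎

If $n=2$ or $n=5$, Lemma 5 forces $(\kappa,A)=(1,1)$ or $(1,3)$ respectively. In both cases $F(s)=1+2s$, and we obtain the two solutions in Theorem A. It remains to exclude
$$\varepsilon=0,\ \ n=34,66,98,\dots\qquad\text{and}\qquad\varepsilon=1,\ \ n=69,133,197,\dots$$

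### 6.2. The basic inequality

Put $\Pi=\prod_{p\ge5}p^{v_p(X)}$. By Lemmas 3 and 5, the real absolute value of $X$ is at most $(2n+1)\Pi/3$. Lemma 1 then gives
$$(3/2)^{n/2}\le C\,\Pi,\qquad C=\frac{2n+1}3\cdot\begin{cases}\sqrt{12/Q}&(\varepsilon=0),\\ \sqrt{6Q_0/Q}&(\varepsilon=1).\end{cases} \tag{11}$$
Since $m$ is even, $Q=\frac23n(n+1)-m^2$ is a positive multiple of $4/3$. Hence $Q_0/Q\le1+n(n+1)/4\le(n+1)^2/4$, and
$$C\le2n+1\quad(\varepsilon=0),\qquad C\le(2n+1)(n+1)/\sqrt6\quad(\varepsilon=1). \tag{12}$$

**Lemma 6.** *If $p\ge11$, $p>n/8$ and $v_p(X)>0$, then $a/3<p\le\kappa$.*

*Proof.* We have $p^2>A$. By Lemma 4(a) and (b), $\lfloor k/p\rfloor=2\kappa_1$ and $\lfloor a/p\rfloor=2A_1$ with $1\le\kappa_1\le A_1$. Moreover $\kappa_1+A_1\le n/p<8$. At $b^2=-2$, the values of $T_{A_1+\kappa_1,\,A_1-\kappa_1}$ are as follows.

| $\kappa_1$ | Values for $A_1=\kappa_1,\dots,7-\kappa_1$ |
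|---|---|
| $1$ | $0,\ -3,\ -8,\ -15,\ -24,\ -35$ |
| $2$ | $-14,\ -30,\ -45,\ -49$ |
| $3$ | $-48,\ -21$ |

No nonzero entry has a prime factor above $7$. So Lemma 4(d) forces $\kappa_1=A_1=1$. ∎

Rosser and Schoenfeld [RS, Theorems 9, 12, 13] give, for all $t>0$,
$$\vartheta(t)<1.02\,t,\qquad\psi(t)<1.04\,t,\qquad\psi(t)-\vartheta(t)<1.43\sqrt t.$$
Let $\sigma(t)$ be the sum of $\log p$ over the powers $p^i\le t$ with $p\ge5$ and $i\ge2$. Then
$$\sigma(t)\le0.073\,t.$$
For $t\ge400$ this follows from the third bound. For $t<400$ it suffices to check the jumps at $25,49,121,125,169,289,343,361$. The largest ratio is $(\log35)/49<0.073$.

Below we use $\frac12\log\frac32>0.2027$.

### 6.3. The case $n=34$

Here $Q=2380/3-m^2>0$, so $Q\ge28/3$ and $C<27$. By Lemma 4(b), the primes $5$ and $7$ together contribute at most $35$ to $\Pi$.

If $a\ge3\kappa$, Lemma 6 gives $\Pi\le35$. If $a<3\kappa$, then $\kappa=15$ or $17$. The only further primes that can contribute positively are then $13$ and $17$, each at most once. But $v_{23}(X)$ and $v_{29}(X)$ are negative by Lemma 4(c). So again $\Pi\le35$.

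Thus $C\Pi<945<(3/2)^{17}$, contradicting (11).

### 6.4. The case $n\ge66$ and $a\ge3\kappa$

Here $\kappa\le2n/5$. Lemmas 6 and 4(b) give
$$\Pi\le\prod_{5\le p\le n/8}p^{\lfloor\log_p\kappa\rfloor}. \tag{13}$$
Hence
$$\log\Pi\le\vartheta(n/8)-\log6+\sigma(2n/5)\le0.1567\,n-\log6.$$
So (11) implies $0.046\,n\le\log(C/6)$. By (12), this is false for $\varepsilon=0$, $n\ge98$, and for $\varepsilon=1$, $n\ge197$.

For the three remaining values of $n$, (12) and (13) give:

| $n$ | $C\le$ | $\Pi\le$ | $(3/2)^{n/2}>$ |
|---|---|---|---|
| $66$ | $133$ | $5^2\cdot7$ | $6\cdot10^5$ |
| $69$ | $4000$ | $5^2\cdot7$ | $10^6$ |
| $133$ | $15000$ | $5^2\cdot7^2\cdot11\cdot13$ | $10^{11}$ |

Each row contradicts (11).

### 6.5. The case $n\ge66$ and $a<3\kappa$

Here $27\le\kappa\le A<3\kappa/2$, $m<n/5$ and $2n+1\le5k/2$. Therefore $Q\ge\frac{47}{75}n(n+1)$, and the definition of $C$ gives $C\le3k^\varepsilon$.

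Let $\Lambda$ be the von Mangoldt function. By Lemma 4(a) and (c),
$$\log\Pi\le\sum_{\substack{q\le A\\ \lfloor k/q\rfloor\text{ even}}}\Lambda(q)-\sum_{A<p\le k}\log p.$$
Legendre's formula gives $\log(k!/\kappa!^2)=\sum_{\lfloor k/q\rfloor\text{ odd}}\Lambda(q)$. Since $\lfloor k/q\rfloor=1$ for $A<q\le k$, we get
$$\log\Pi\le\psi(A)-\log\frac{k!}{\kappa!^2}+\sum_{\substack{A<p^i\le k\\ i\ge2}}\log p.$$
The interval $(A,k]$ contains at most one power of $2$ and at most one power of $3$. It does not contain $25$. So the last sum is at most $\sigma(k)+\log(6/5)$. Also
$$\frac{k!}{\kappa!^2}=k^\varepsilon\binom{2\kappa}{\kappa}\ge\frac{k^\varepsilon4^\kappa}{2\sqrt\kappa}.$$
Substituting these bounds in (11) gives
$$0.2027(\kappa+A)\le1.04A-\kappa\log4+0.073(2\kappa+1)+\log(7.2\sqrt\kappa).$$
Since $A<3\kappa/2$, this implies $0.18\,\kappa\le\log(8\sqrt\kappa)$, which is false for $\kappa\ge27$.

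So $(2,0)$ and $(5,2)$ are the only solutions. The corresponding solid harmonics are $r^2P_2(\cos\theta)$ and $r^5P_5^2(\cos\theta)e^{\pm2i\varphi}$. They span the space stated in Theorem A. ∎
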